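\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BF}{\mathbb{F}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\pinch}{pinch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Int}{int}

\title{Normalized Euler numbers of plane bundles in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if the total space of a plane bundle $E$ over a closed surface $S$ of genus at least two has a complete hyperbolic metric, then $|e(E)|\leq C|\chi(S)|$ for a universal $C$. This is the Gromov--Lawson--Thurston conjecture up to the value of the constant. More generally, the best pinching of a complete negatively curved metric on $E$ is $1+|e(E)/\chi(S)|$, up to universal factors.

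We also show that no linear inequality holds for hyperbolic $4$-manifolds that are merely homotopy equivalent to $S$. There, the self-intersection number can be as large as $c|\chi(S)|^{4/3}$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

We start with some history. Our results are stated in \S\ref{results}.

Let $S$ be a closed, connected, oriented surface of genus at least two. An oriented plane bundle $E\to S$ is determined by its Euler number $e(E)$, which is the self-intersection number of the zero section. We call the ratio
$$e(E)/|\chi(S)|$$
the \emph{normalized Euler number} of $E$. It does not change when $E$ is pulled back to a finite cover of $S$.

Which of these bundles have a complete hyperbolic metric on their total space? The trivial bundle does, since a Fuchsian group acts on $\BH^4$. The first nontrivial examples were found by Gromov--Lawson--Thurston \cite{GLT}, Kuiper \cite{Kuiper} and Kapovich \cite{Kap89}. Later, Luo \cite{Luo} realized the normalized Euler number $1/2$, and Anan'in--Chiovetto \cite{AC} realized $3/5$. It was asked in \cite{GLT} whether one always has
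\begin{equation}\label{glt}
|e(E)|\leq|\chi(S)|,
\end{equation}
in analogy with the Milnor--Wood inequality. This is now called the Gromov--Lawson--Thurston conjecture. The same question has been raised for complex hyperbolic metrics, see \cite{AGG}.

If the zero section is isotopic to an embedded minimal surface, \eqref{glt} follows from the equations of Gauss and Ricci. In dimension four, though, a minimal surface can have many double points, and these contribute to $e(E)$. The best general estimate we know of is the following.

\begin{theorem}[Kapovich \cite{Kap92}]
If the total space of $E$ has a complete hyperbolic metric, then $|e(E)|$ is bounded by a function of $\chi(S)$.
\end{theorem}

Kapovich's function is doubly exponential. So, it leaves open the basic problem of whether the normalized Euler numbers of hyperbolic plane bundles are bounded at all.

There is a parallel problem in variable curvature. Anderson \cite{Anderson} showed that every vector bundle over a closed negatively curved manifold has a complete metric with sectional curvatures in some interval $[-\Lambda,-1]$. Write $\pinch(E)$ for the infimum of the possible $\Lambda$. How does it depend on $E$? For bases of dimension at least three, Belegradek \cite{Bel98,Bel01} proved finiteness theorems under a bound on the pinching. They rest on a compactness property that surface groups do not have.

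\subsection{Main results}\label{results}
We solve both problems. Below, a constant is \emph{universal} if it depends on nothing.

\begin{theorem}\label{hyp}
There is a universal $C$ such that if the total space of $E\to S$ has a complete real or complex hyperbolic metric, then
$$|e(E)|\leq C\,|\chi(S)|.$$
\end{theorem}

We make no assumption on the injectivity radius or on the ends, so the holonomy may contain parabolics or be geometrically infinite. Finite covers of the examples above show that linear growth in $|\chi(S)|$ is optimal. However, our $C$ is large, and we do \emph{not} prove \eqref{glt} with the conjectured constant $1$.

\begin{theorem}\label{pinching}
There is a universal $c>0$ such that for every $E\to S$,
$$c\left(1+\frac{|e(E)|}{|\chi(S)|}\right)\ \leq\ \pinch(E)\ \leq\ 4+8\,\frac{|e(E)|}{|\chi(S)|}.$$
\end{theorem}

The number $e(E)$ makes sense for any oriented $4$-manifold $M$ homotopy equivalent to $S$, as the self-intersection of a generator of $H_2(M;\BZ)$. One might expect Theorem \ref{hyp} to hold in that generality, say for reasons of bounded cohomology. It does not.

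\begin{theorem}\label{knotted}
There is a $c>0$ and a sequence of oriented convex cocompact hyperbolic $4$-manifolds $M_m$, homotopy equivalent to closed oriented surfaces $S_m$ of genus tending to infinity, such that the generator $a_m$ of $H_2(M_m;\BZ)$ satisfies
$$|a_m\cdot a_m|\geq c\,|\chi(S_m)|^{4/3}.$$
\end{theorem}

\subsection{The proof, and embedded surfaces in general}
Theorem \ref{hyp} and the lower bound in Theorem \ref{pinching} come from one statement.

\begin{theorem}[Embedded surfaces, arbitrary pinching]\label{main}
There is a universal $C$ as follows. Let $M$ be a complete oriented Riemannian $4$-manifold with sectional curvatures in $[-\Lambda,-1]$. Let $S\subset M$ be a smoothly embedded, $\pi_1$-injective, closed, connected, oriented surface of genus at least two. Then
$$|S\cdot S|\leq C\,\Lambda\,|\chi(S)|.$$
\end{theorem}

To get Theorem \ref{hyp}, apply this to the zero section with $\Lambda=4$. The lower bound in Theorem \ref{pinching} follows in the same way, since $\pinch(E)\geq1$.

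Our use of nerves follows the work of Abert, Bergeron, Biringer and Gelander \cite{ABBG} on normalized Betti numbers, which builds on ideas of Elek, Bowen and Gelander. They model the thick part of a manifold by the nerve of a net, a complex of bounded degree whose size is linear in the volume. They then control the boundary of the region so modeled, and use Mayer--Vietoris to see that the rest of the manifold has little effect on the normalized invariant. We use similar tools in a manifold of infinite volume, normalizing by the area of a surface. Since we want a bound and not a limit, we can do without their random choice of net.

In outline, straightening $S$ gives a cycle of area $O(\Lambda|\chi(S)|)$, once the curvature is scaled into $[-1,0]$. In a deep finite cover, this cycle stays in the thick part. Pushing it into the nerve of a net shows that $[S]$ is carried by a domain $N$ whose boundary has bounded geometry and linear volume. This alone does not bound $S\cdot S$ linearly, as Theorem \ref{knotted} shows. The second ingredient is the signature defect of a double cover. For the boundary of a tubular neighborhood of $S$, the defect is about $S\cdot S/2$. For $\partial N$ it is at most linear in the volume, by a theorem of Cheeger and Gromov. Mayer--Vietoris shows that the two defects are close, even though we know nothing about the position of $S$ relative to $N$.

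The use of signatures of branched covers to study embedded surfaces goes back to Rokhlin \cite{Rokhlin} and Hsiang--Szczarba \cite{HS}. Cha \cite{Cha} used Cheeger--Gromov type bounds to estimate the complexity of lens spaces from below, and a related comparison of signature and geometry for knots is due to Davies--Juh\'asz--Lackenby--Toma\v{s}ev \cite{DJLT}. The upper bound in Theorem \ref{pinching} is a quantitative form of Anderson's construction. Theorem \ref{knotted} combines the necklace groups of \cite{GLT} with the four-thirds power law for thick links, due to Buck \cite{Buck} and Cantarella--Kusner--Sullivan \cite{CKS}.

\section{Signature defects and simplicial approximation}

In this section we prove the two estimates behind Theorem \ref{main}. All Betti numbers $b_i$ are taken with coefficients in $\BF_2$.

\subsection{The defect of a double cover}
Let $Y$ be a closed oriented $3$-manifold, possibly disconnected. A class $w\in H^1(Y;\BF_2)$ determines a double cover $\hat Y$. Choose a metric on $Y$ and set
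$$\alpha(Y,w)=2\eta(Y)-\eta(\hat Y),$$
where $\eta$ is the eta invariant of the signature operator. If $X$ is a compact oriented $4$-manifold and $w\in H^1(X;\BF_2)$, the Atiyah--Patodi--Singer theorem \cite{APS} gives
\begin{equation}\label{aps}
\alpha(\partial X,w)=\sigma(\hat X)-2\sigma(X)=\sigma(X;\BZ^w)-\sigma(X).
\end{equation}
Here $\sigma$ is the signature, and $\sigma(X;\BZ^w)$ is the signature of the intersection form with coefficients twisted by $w$. The second equality comes from splitting $H_2(\hat X;\BR)$ into eigenspaces of the deck transformation. Taking $X=Y\times[0,1]$ shows that $\alpha$ does not depend on the metric.

The following computation is classical.

\begin{lemma}\label{circlebundle}
Let $T\to S$ be an oriented disc bundle with Euler number $e$, and suppose $w\in H^1(\partial T;\BF_2)$ is nonzero on the fiber. Then $\alpha(\partial T,w)=e/2-\sgn e$.
\end{lemma}

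\begin{proof}
The double cover of $\partial T$ extends to a double cover $\hat T\to T$ branched along the zero section, where $\hat T$ is the disc bundle with Euler number $e/2$. Both $T$ and $\hat T$ have signature $s=\sgn e$.

The oriented bordism group $\Omega_3(B(\BZ/2))$ has order two, so two copies of $(\partial T,w)$ bound some $(X,w)$. Glue two copies of $T$ to $-X$ to get a closed manifold $Z$. It has a double cover $\hat Z$ branched along the union $F$ of the two zero sections. Hirzebruch's formula \cite{Hirzebruch} says that $\sigma(\hat Z)=2\sigma(Z)-\frac12F\cdot F$. By additivity of the signature, this reads
$$2s-\sigma(\hat X)=4s-2\sigma(X)-e.$$
So $2\alpha(\partial T,w)=e-2s$, by \eqref{aps}.
\end{proof}

\subsection{Nets, nerves and small carriers}
We say that a subset $A\subset M$ \emph{carries} a class in $H_2(M;\BZ)$ if the class comes from $H_2(A;\BZ)$. The \emph{area} of a Lipschitz singular $2$-chain is the sum of the parametrized areas of its simplices, counted with multiplicity.

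\begin{proposition}\label{carrier}
There is a universal $C_1$ as follows. Let $M$ be a complete oriented $4$-manifold with sectional curvatures in $[-1,0]$, and let $z$ be an integral Lipschitz $2$-cycle in $M$. Suppose that the injectivity radius is at least $10$ at all points within distance $10$ of the support of $z$. Then $[z]$ is carried by a compact $4$-dimensional submanifold $N\subset M$ with smooth boundary, such that
$$b_1(\partial N)+|\alpha(\partial N,w)|\leq C_1\area(z)\quad\text{for all } w\in H^1(\partial N;\BF_2).$$
\end{proposition}

We will use three known results.

\begin{enumerate}
\item[(A)] \emph{Deformation} (Federer--Fleming \cite{FF}, see also \cite[\S10.3]{Epstein}). In a finite simplicial complex of dimension at most $D$, made of regular unit simplices, an integral Lipschitz $2$-cycle $z$ is homologous to a simplicial cycle with at most $c(D)\area(z)$ triangles.
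\item[(B)] \emph{Chopping} (Cheeger--Gromov \cite{CG91}). Let $X$ be a compact subset of a complete $n$-manifold with sectional curvatures in $[-1,1]$, and let $X_1$ be its $1$-neighborhood. There is a compact domain $N$ with smooth boundary such that $X\subset N\subset X_1$, $\vol(\partial N)\leq c(n)\vol(X_1)$, and the second fundamental form of $\partial N$ has norm at most $c(n)$.
\item[(C)] \emph{The eta bound} (Cheeger--Gromov \cite{CG85}). There is a universal $c$ such that $|\eta(Y)|\leq c\vol(Y)$ for every closed oriented $3$-manifold $Y$ with sectional curvatures in $[-1,1]$ and injectivity radius at least $1$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{carrier}]
Write $x\preceq y$ if $x$ is at most a universal multiple of $y$. A cycle of small area may have long thin pieces, so we cannot just take a neighborhood of its support. We first get rid of these pieces.

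\begin{claim}\label{balls}
The class $[z]$ is carried by a union of $n\preceq\area(z)$ balls of radius $2$, centered on the support of $z$.
\end{claim}

\begin{proof}
Let $P$ be a maximal $1$-separated subset of the support of $z$. Let $O$ be the union of the open balls $B(p,2)$, $p\in P$, and let $\mathcal N$ be the nerve of this cover of $O$. The balls $B(p,1/2)$ are embedded and disjoint, so volume comparison gives a universal bound for the degree of $\mathcal N$, and hence for its dimension.

Set $\psi_p=\max\{0,2-d(p,\cdot)\}$, and let $\Phi:O\to\mathcal N$ be the map with barycentric coordinates $\psi_p/\sum_q\psi_q$. On the support of $z$ we have $\sum_q\psi_q\geq1$, and only boundedly many terms are nonzero near each point. So $\Phi$ has a universal local Lipschitz constant there, and $\area(\Phi_*z)\preceq\area(z)$. By (A), the cycle $\Phi_*z$ is homologous to a simplicial cycle $z'$ whose support has $n\preceq\area(z)$ vertices.

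By nonpositive curvature and the injectivity radius bound, all nonempty intersections of our balls are convex. The Nerve Lemma then gives a homotopy inverse $\Psi:\mathcal N\to O$ of $\Phi$ that takes each simplex into the union of the balls corresponding to its vertices. (This form of the lemma is written out in \cite[\S4.2]{ABBG}.) The cycle $\Psi_*z'$ is homologous to $z$, and lies in the balls around the $n$ vertices of $z'$.
\end{proof}

Apply (B) to the closure of this union of balls. We get a compact domain $N$ that carries $[z]$ and lies within distance $3$ of the support of $z$. Set $Y=\partial N$. By volume comparison,
$$\vol(Y)\preceq n\preceq\area(z).$$

\begin{claim}
The sectional curvatures of $Y$ are universally bounded, and its injectivity radius has a universal positive lower bound.
\end{claim}

\begin{proof}
The first statement follows from the Gauss equation. For the second, by Klingenberg's lemma it suffices to bound from below the length of a closed geodesic $\gamma$ of $Y$. As a curve in $M$, it has curvature at most $c=c(4)$. If its length is less than $\min\{1,1/c\}$, it lies in an embedded ball around $\gamma(0)$. With $\gamma$ parametrized by arc length and $r(t)=d(\gamma(0),\gamma(t))$, Hessian comparison gives
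$$(r^2/2)''\geq1-cr>0.$$
This is impossible for a periodic function.
\end{proof}

After rescaling by a universal factor, (C) applies to $Y$ and to all its double covers. Hence $|\alpha(Y,w)|\preceq\vol(Y)$ for every $w$. Also, a net in $Y$ at a small universal scale gives a cover by convex balls, whose nerve has bounded degree and $\preceq\vol(Y)$ vertices. So $b_1(Y)\preceq\vol(Y)$ as well.
\end{proof}

\subsection{Comparing two carriers}
The next proposition is purely topological. It is the only place where we use that $S$ is embedded.

\begin{proposition}\label{compare}
Let $M$ be an oriented $4$-manifold without boundary, and let $S\subset M$ be a smoothly embedded closed, connected, oriented surface of genus $g$ whose inclusion is a homotopy equivalence. Assume that $e=S\cdot S$ is even. If a compact $4$-dimensional submanifold $N\subset M$ carries $[S]$, then for some $w\in H^1(\partial N;\BF_2)$ we have
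$$|e|\leq14+8g+4\,b_1(\partial N)+2\,|\alpha(\partial N,w)|.$$
\end{proposition}

\begin{proof}
Homology and cohomology have $\BF_2$ coefficients unless we say otherwise. For a compact $4$-dimensional submanifold $A\subset M$, write $X_A=M\setminus\Int A$. Duality identifies $H^2(M,X_A)$ with $H_2(A)$, so there is an exact sequence
\begin{equation}\label{seq}
H^1(M)\longrightarrow H^1(X_A)\overset{\delta}{\longrightarrow}H_2(A)\longrightarrow H^2(M),
\end{equation}
which is natural with respect to enlarging $A$. The last map takes a class $a$ to the functional $x\mapsto a\cdot x$ on $H_2(M)$. Since $H_2(M)$ is generated by $[S]$ and $e$ is even, this map is zero.

Let $T$ be a closed tubular neighborhood of $S$. Pick $a_T\in H_2(T)$ and $a_N\in H_2(N)$ that map to $[S]$, and pick classes
$$w_T\in H^1(X_T),\quad w_N\in H^1(X_N),\qquad\delta w_T=a_T,\quad\delta w_N=a_N.$$
As $a_T$ is dual to the Thom class, $w_T$ is nonzero on the fiber of $\partial T$.

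Choose a compact $4$-dimensional submanifold $W$ that contains $T\cup N$ in its interior, and is large enough that $a_T=a_N$ in $H_2(W)$. By \eqref{seq} for $W$, the class $w_N-w_T$ on $X_W$ extends to $M$. Subtracting such an extension from $w_N$, we may assume that
\begin{equation}\label{agree}
w_N|_{\partial W}=w_T|_{\partial W}.
\end{equation}
We have no control on the topology of $W$, but it turns out that we need none.

\begin{claim}\label{cobordism}
For $A=T$ and $A=N$, we have
$$|\alpha(\partial W,w_A)-\alpha(\partial A,w_A)|\leq2\big(1+b_1(\partial A)\big).$$
\end{claim}

\begin{proof}
Set $V=W\setminus\Int A$, and let $L$ be either $\BZ$ or $\BZ^{w_A}$. By \eqref{aps}, it suffices to show that the rank $r$ of the intersection form on $H_2(V;L)$ is at most $1+b_1(\partial A)$.

The local system $L$ is defined on all of $X_A\supset V$. So the group $H=H_2(X_A;L)$ has an integer valued intersection form, which pulls back to that of $V$. In particular, there are $x_1,\ldots,x_r\in H$ with nonsingular intersection matrix. The map $y\mapsto(y\cdot x_1,\ldots,y\cdot x_r)$ takes $H$ onto a free abelian group of rank $r$, so $r\leq\dim H/2H$. The coefficient sequence $0\to L\overset{2}{\to}L\to\BF_2\to0$ shows that $H/2H$ embeds in $H_2(X_A)$. Hence $r\leq b_2(X_A)$.

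Finally, the Mayer--Vietoris sequence
$$H_2(\partial A)\longrightarrow H_2(A)\oplus H_2(X_A)\longrightarrow H_2(M)$$
gives $b_2(X_A)\leq1+b_2(\partial A)$, and $b_2(\partial A)=b_1(\partial A)$ by duality.
\end{proof}

We have $b_1(\partial T)\leq2g+1$. So Lemma \ref{circlebundle}, equation \eqref{agree} and Claim \ref{cobordism} give
$$\frac{|e|}2-1\leq|\alpha(\partial T,w_T)|\leq|\alpha(\partial N,w_N)|+2\big(1+b_1(\partial N)\big)+2(2g+2),$$
which is the desired inequality.
\end{proof}

\section{Pinched curvature and Theorems \ref{main} and \ref{pinching}}

\subsection{The proof of Theorem \ref{main}}
Pass to the cover of $M$ with fundamental group $\pi_1S$. The surface $S$ lifts, with the same normal bundle. Both spaces are aspherical, so we may assume that $S\hookrightarrow M$ is a homotopy equivalence. Write $g$ for the genus, $\chi=\chi(S)$ and $e=S\cdot S$.

Represent $[S]$ by a sum of $4g-2\leq3|\chi|$ singular triangles. Straighten them, replacing each edge by a geodesic and each triangle by the geodesic cone from a vertex to the opposite side. In curvature at most $-1$, such a triangle has area at most $\pi$, see \cite[\S1.2]{Gromov}. Now multiply all lengths by $\sqrt\Lambda$. The sectional curvatures then lie in $[-1,0]$, and $[S]$ is represented by a Lipschitz cycle $z$ with
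$$\area(z)\leq3\pi\Lambda|\chi|.$$

The cycle $z$ may go deep into the thin part of $M$. We fix this with a finite cover, which costs nothing because the inequality we want is linear.

\begin{claim}
There is a connected cover $M'\to M$ of finite even degree $k$ in which the preimage $z'$ of $z$ satisfies the hypothesis of Proposition \ref{carrier}.
\end{claim}

\begin{proof}
Let $Q$ be a compact subset of the universal cover that projects onto the closed $10$-neighborhood of the support of $z$. Only finitely many nontrivial deck transformations move some point of $Q$ by at most $20$. Surface groups are residually finite and have subgroups of index two, so some normal subgroup of finite even index contains none of these elements. By normality, it contains none of their conjugates. Take the corresponding cover.
\end{proof}

The preimage $S'\subset M'$ of $S$ is connected and embedded, and its inclusion is a homotopy equivalence. It has genus $1+k|\chi|/2$ and even self-intersection $ke$. Moreover, $[S']=[z']$ and $\area(z')=k\area(z)$. Let $N\subset M'$ be given by Proposition \ref{carrier}. Then Proposition \ref{compare} says that
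$$k|e|\leq22+4k|\chi|+4C_1\cdot3\pi\Lambda k|\chi|.$$
Dividing by $k$, and using that $k|\chi|\geq4$ and $\Lambda\geq1$, we get
$$|e|\leq(10+12\pi C_1)\,\Lambda\,|\chi|.$$
This proves Theorem \ref{main}. \qed

\subsection{Metrics with linear pinching}
To finish the proof of Theorem \ref{pinching}, we need to establish the upper bound. Write $\nu=|e(E)/\chi(S)|$ and set
$$\kappa=\frac1{2+4\nu}\leq\frac12.$$
It suffices to construct a complete metric on $E$ with curvatures in $[-2,-\kappa]$, since $2/\kappa=4+8\nu$.

Let $h$ be a metric on $S$ of constant curvature $-\kappa$, so that its area is $2\pi|\chi(S)|/\kappa$. The unit circle bundle of $E$ has a connection form $\theta$, with period $2\pi$ on the fiber, such that
$$d\theta=2\tau\,\vol_h,\qquad|\tau|=\kappa\nu/2\leq1/8,$$
where $\tau$ is a constant. The formula
$$dr^2+\sinh^2r\ \theta^2+\cosh^2r\ h$$
defines a smooth complete metric on $E$.

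Let $\zeta^2,\zeta^3$ be a local oriented orthonormal coframe for $h$, with connection form $\beta$. We use the coframe $\omega^0=dr$, $\omega^1=\sinh r\,\theta$ and $\omega^j=\cosh r\,\zeta^j$, $j=2,3$. Set
$$A=\frac{\tau\sinh r}{\cosh^2r},\qquad B=\frac{\tau}{\cosh^3r},$$
and note that $|A|,|B|\leq1/8$. The connection forms are
\begin{gather*}
\omega^1_0=\coth r\,\omega^1,\qquad\omega^2_0=\tanh r\,\omega^2,\qquad\omega^3_0=\tanh r\,\omega^3,\\
\omega^1_2=A\omega^3,\qquad\omega^1_3=-A\omega^2,\qquad\omega^2_3=\beta-A\omega^1.
\end{gather*}
The second structure equation gives the curvatures of the coordinate planes:
\begin{gather*}
K_{01}=K_{02}=K_{03}=-1,\qquad K_{12}=K_{13}=A^2-1,\\
K_{23}=-\frac{\kappa+\sinh^2r}{\cosh^2r}-3A^2\ \in\ \Big[-1-\frac3{64},\,-\kappa\Big].
\end{gather*}
Up to the usual symmetries, the only other components of the curvature tensor that can be nonzero are $R_{0123}=\pm2B$ and $R_{0213},R_{0312}=\pm B$. So, a plane with unit Pl\"ucker coordinates $(x_{ij})$ has curvature
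$$K=\sum_{i<j}K_{ij}x_{ij}^2\ \pm4Bx_{01}x_{23}\pm2Bx_{02}x_{13}\pm2Bx_{03}x_{12}.$$
Let $s=x_{02}^2+x_{13}^2+x_{03}^2+x_{12}^2$. The Pl\"ucker relation gives
$$|x_{01}x_{23}|\leq|x_{02}x_{13}|+|x_{03}x_{12}|\leq s/2,$$
so the last three terms contribute at most $3|B|s\leq3s/8$ in absolute value. Hence
$$-2\leq K\leq-x_{01}^2-\kappa x_{23}^2-\Big(\frac{63}{64}-\frac38\Big)s\leq-\kappa,$$
and Theorem \ref{pinching} follows. \qed

\section{Knotted necklaces and Theorem \ref{knotted}}

Following \cite{GLT}, we associate a surface group in $\mathrm{Isom}^+(\BH^4)$ to a closed chain of spheres in $\BR^3$, and express its self-intersection number as a linking number. We use chains that follow the cubic lattice, since these can fill a definite fraction of a large cube.

\subsection{Lattice knots}
A \emph{lattice link} is a finite union of disjoint, oriented, simple closed edge paths in the grid $\BZ^3$. At a vertex $x_i$ of such a path, let $R_i$ be the Euclidean reflection that exchanges the two neighbors $x_{i-1}$ and $x_{i+1}$. It fixes $x_i$ and is a symmetry of the grid.

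For a lattice link $L$, we define a four-strand cable $L'$. Translate the line through each edge $[x_i,x_{i+1}]$ by a small $\epsilon>0$ in each of the four coordinate directions normal to it. Keep the segments of these four lines between the mirrors of $R_i$ and $R_{i+1}$, oriented like the edge. As $R_i$ exchanges the two families of lines at $x_i$, the segments match up along the mirrors, and form a link $L'$ disjoint from $L$. Set
$$\ell(L)=\lk(L,L').$$
This number does not change when $L$ is dilated by a positive integer.

\begin{lemma}\label{coils}
There are lattice knots $K_m$ with $O(m^3)$ edges and $|\ell(K_m)|=8m^4+O(m^2)$, in which nonconsecutive vertices are at distance at least $\sqrt2$.
\end{lemma}

\begin{proof}
For $1\leq i,j\leq m$, consider the rectangles
\begin{align*}
A_{ij}&=\{(x,y,z)\ |\ \max\{|x|,|y|\}=2m+i,\ z=j\},\\
B_{ij}&=\partial\big([2m+1-i,\,3m+i]\times\{j\}\times[1-i,\,m+i]\big).
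\end{align*}
They are disjoint, and each has length $O(m)$. Two rectangles in the same family have linking number $0$. With suitable orientations, two rectangles in different families always have linking number $1$. A single planar rectangle has $\ell=0$, so the union $L$ of all of them has $\ell(L)=8m^4$.

Call two rectangles adjacent if they pass at distance $1$ from each other. The adjacency graph is connected. Dilate $L$ by $10$, and for each edge of a spanning tree of this graph, cut the two rectangles where they are close and reconnect them to each other, respecting orientations. We can do these $2m^2-1$ modifications in disjoint boxes of bounded size. The effect of each on the linking number $\ell$ depends only on the old and new tangles in the box, and there are finitely many possibilities for these. So we get a knot with $O(m^3)$ edges and $\ell=8m^4+O(m^2)$. A further dilation by $2$ gives the condition on distances.
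\end{proof}

\subsection{Necklace groups}
Theorem \ref{knotted} will follow from Lemma \ref{coils} and the next proposition.

\begin{proposition}\label{necklace}
Let $K$ be a lattice knot with $n$ edges, whose nonconsecutive vertices are at distance at least $\sqrt2$. There is an oriented convex cocompact hyperbolic $4$-manifold $M$, homotopy equivalent to a closed oriented surface of Euler characteristic $10-4n$, such that the generator $a$ of $H_2(M;\BZ)$ has $|a\cdot a|=2|\ell(K)|$.
\end{proposition}

\begin{proof}
Write $x_i$, $i\in\BZ/n$, for the vertices of $K$, and note that $n$ is even. Set
$$\vartheta=\frac{\pi}{2n},\qquad\rho=\frac1{2\cos(\vartheta/2)}\in\Big(\frac12,\frac1{\sqrt2}\Big).$$
In the upper half space $\BH^4=\BR^3\times(0,\infty)$, let $P$ be the complement of the open half balls of radius $\rho$ centered at the $x_i$. This is a convex polyhedron with one face $F_i$ for each $i$. Consecutive faces meet at angle $\vartheta$ along a hyperbolic plane $E_i=F_i\cap F_{i+1}$. All other pairs of faces are at positive distance.

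Let $\iota_i$ be the composition of $R_i$ with the inversion in the $i$th sphere. It is an orientation preserving involution of $\BH^4$. It preserves $F_i$ and acts there as $R_i$, exchanging $E_{i-1}$ and $E_i$, and it takes $P$ to the other side of $F_i$.

\begin{claim}\label{poincare}
The $\iota_i$ generate a convex cocompact discrete group $G$ with fundamental polyhedron $P$, and
$$G=\langle\iota_1,\ldots,\iota_n\ |\ \iota_1^2,\ldots,\iota_n^2,\ (\iota_n\cdots\iota_1)^4\rangle.$$
\end{claim}

\begin{proof}
The planes $E_i$ form a single cycle under the face pairings, with angle sum $n\vartheta=\pi/2$. The cycle transformation $\iota_n\cdots\iota_1$ acts on $E_0$ as $R_n\cdots R_1$. Since $n$ is even, this product is an orientation preserving symmetry of the grid that fixes both $x_0$ and $x_1$. So its order divides $4$. Therefore, going around the cycle four times fixes $E_0$ pointwise, and gives total angle $2\pi$. Since disjoint faces are at positive distance, Poincar\'e's polyhedron theorem \cite{EP} applies, and gives the fundamental polyhedron and the presentation.

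Every ideal point of $P$ has a neighborhood that is covered by finitely many translates of $P$. So these points all lie in the domain of discontinuity, and $G$ is convex cocompact.
\end{proof}

Thus $G$ is the orbifold fundamental group of a sphere with $n$ cone points of order $2$ and one of order $4$. Map it onto the dihedral group $\langle s,t\ |\ s^2,t^2,(ts)^4\rangle$ by sending $\iota_1$ to $s$ and all other $\iota_i$ to $t$. This map is injective on the cone point groups. So its kernel $\Gamma$ is a closed oriented surface group of index $8$, with Euler characteristic
$$8\Big(2-\frac n2-\frac34\Big)=10-4n.$$
Set $M=\Gamma\backslash\BH^4$.

It remains to compute the self-intersection. Both $K$ and $K'$ lie in the union of the open balls of radius $\rho$ around the $x_i$, so they lift vertically to disjoint $1$-cycles $c,c'\subset\partial P$. By construction, $\iota_i$ takes each of $c\cap F_i$ and $c'\cap F_i$ to itself, reversing its orientation. Let $D,D'\subset P$ be the geodesic cones over $c,c'$ from two interior points of $P$. Then
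$$\sum_{\gamma\in G}\gamma D\qquad\text{and}\qquad\sum_{\gamma\in G}\gamma D'$$
are locally finite cycles, and they descend to classes $a,a'\in H_2(M;\BZ)$.

The cone $D$ is an embedded $n$-gon that meets $\partial P$ only in its boundary. The face pairings fold each of its sides in half, producing the orbifold above. By Claim \ref{poincare}, the union of the translates of $D$ is a copy of the universal cover of this orbifold, so it is a plane. Its quotient by $\Gamma$ is then a closed surface whose inclusion in $M$ is a homotopy equivalence. Hence $a$ is a generator.

Letting the offset in the definition of $K'$ vary from $0$ to $\epsilon$, and lifting to $\partial P$, we get $2$-chains $u_i\subset F_i$ with
$$\iota_iu_i=-u_i,\qquad\partial\sum_iu_i=c'-4c.$$
The cycle $D'-4D-\sum_iu_i$ bounds in the convex set $P$, and the $G$-translates of each $u_i$ cancel in pairs. So $a'=4a$.

Finally, as $c$ and $c'$ are disjoint and invariant under the face pairings, our two cycles meet only in the interiors of the eight copies of $P$ that make up $M$. Each copy contributes $D\cdot D'$, since $G$ preserves orientation. Sliding vertical lines down identifies the Euclidean closure of $P$ with the closed upper half space, and takes $c,c'$ to $K,K'$. So $D\cdot D'=\pm\lk(K,K')$, and
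$$4\,a\cdot a=a\cdot a'=\pm8\,\ell(K).\qedhere$$
\end{proof}

\subsection{The proof of Theorem \ref{knotted}}
Apply Proposition \ref{necklace} to the knots $K_m$, for large $m$. We get manifolds $M_m$ with $|\chi(S_m)|=O(m^3)$ and $|a_m\cdot a_m|=16m^4+O(m^2)$. The genus tends to infinity with the length of $K_m$, so the theorem follows. \qed

\medskip

There is no conflict with Theorem \ref{main}, since the surface constructed in $M_m$ has eight points where it is a cone over $K_m$. Indeed, Theorem \ref{main} shows that for large $m$, no homotopy equivalence $S_m\to M_m$ is a smooth embedding.

\end{document}
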